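\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\e{\varepsilon}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\U{{\mathcal U}}
\def\T{{\mathcal T}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\UW}{UW}

\begin{document}

\title{Systolic volume of connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the systolic volume of the connected sum of $k$ copies of a closed oriented essential manifold grows like $k/(\log k)^2$ in every dimension at least three, provided the fundamental class does not come from subgroups of order two.
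This proviso is automatic in even dimension and is not needed for the upper bound.
We also bound the Betti numbers of an aspherical manifold in terms of its systolic volume, with the optimal order of growth in even dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this article is the way in which the topology of a closed manifold forces its metrics without short noncontractible loops to have large volume.
In~\cite[\S6]{gro83}, M.~Gromov began to compare the optimal constant in the systolic inequality with various measures of topological complexity.
The first test for such a comparison is the sequence of iterated connected sums of a given manifold, which plays the role of the sequence of surfaces of increasing genus.
For surfaces, the growth rate of the optimal constant has been known since 1994.
In higher dimension, it has not been determined, to our knowledge, for a single essential manifold.
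We determine it here, apart from one exceptional family modelled on the odd-dimensional real projective spaces.
The answer does not depend on the dimension.

\medskip

Unless stated otherwise, manifolds are smooth, connected, closed and oriented.
The \emph{systole} $\sys(M,g)$ of a Riemannian $m$-manifold is the infimum of the lengths of its noncontractible loops.
The \emph{systolic volume} of~$M$ is
\[
\sigma(M) = \inf_g \frac{\vol(M,g)}{\sys(M,g)^m}.
\]
Denote by ${\bf a}_M \in H_m(\pi_1(M);\Z)$ the image of the fundamental class under the classifying map.
The manifold is \emph{essential} if ${\bf a}_M \neq 0$.
By the works of M.~Gromov~\cite{gro83} and I.~Babenko~\cite{bab93}, this happens exactly when $\sigma(M)>0$.
We write $\sharp_k M$ for the connected sum of $k$ copies of~$M$.

\medskip

The systolic volume of the genus~$k$ surface $\sharp_k T^2$ is comparable to $k/(\log k)^2$.
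The lower bound is due to M.~Gromov~\cite{gro83} and the upper bound to P.~Buser and P.~Sarnak~\cite{BuS94}.
For $m \geq 3$, Gromov's comparison with the simplicial volume~\cite{gro83}, \cite{gro96} gives
\begin{equation} \label{eq:gromov}
\sigma(\sharp_k M) \geq c \, \frac{k}{(\log k)^m}
\end{equation}
when the simplicial volume of~$M$ is nonzero.
For other essential manifolds, such as tori, the available lower bound has the form $c \, k \, e^{-C\sqrt{\log k}}$, see~\cite{gro83} and S.~Sabourau~\cite{sab07}.
In the other direction, I.~Babenko and F.~Balacheff discovered in~\cite{BB05} that the growth is sublinear, and later proved in~\cite{BB15} that
\begin{equation} \label{eq:BB}
\sigma(\sharp_k M) \leq C \, \frac{k}{\log k}.
\end{equation}

The same gap between the exponents $1$ and~$m$ used to exist for the systolic volume of the multiples of a homology class, see Definition~\ref{def:cycle}.
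It was closed by I.~Babenko and S.~Sabourau~\cite{BaS}, who showed that
\begin{equation} \label{eq:BS}
\sigma(k \, {\bf a}) \leq C \, \frac{k}{(\log k)^m}.
\end{equation}
Their method is to realize the class by a manifold tiled under a reflection group, following A.~Gaifullin~\cite{gai13}, and to use the linearity of this group to find coverings with logarithmic systole.
The inequality~\eqref{eq:BS} gives no upper bound for connected sums, since the $k$ summands carry $k$ different free factors of the fundamental group.
Together with the case of surfaces, it suggests nevertheless that~\eqref{eq:gromov} should be sharp.

\medskip

It turns out that neither~\eqref{eq:gromov} nor~\eqref{eq:BB} is sharp.
Our first result is obtained by adapting the method of~\cite{BaS} to free products.

\begin{theorem} \label{theo:A}
For every manifold~$M$ of dimension $m \geq 3$, there is a constant~$C_M$ such that for every $k \geq 2$,
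\[
\sigma(\sharp_k M) \leq C_M \, \frac{k}{(\log k)^2}.
\]
\end{theorem}

The converse requires a slight strengthening of essentiality.

\begin{definition} \label{def:fully}
Given a group~$G$, let $R_m(G) \subseteq H_m(G;\Z)$ be the subgroup generated by the images of the groups $H_m(H;\Z)$, where $H$ runs over the subgroups of order two of~$G$.
An $m$-manifold~$M$ is \emph{fully essential} if ${\bf a}_M \notin R_m(\pi_1(M))$.
\end{definition}

For $m>0$, the group $H_m(\Z/2;\Z)$ is trivial if $m$ is even and has order two if $m$ is odd.
Hence an essential manifold is fully essential as soon as its dimension is even, or its fundamental group has no element of order two, or $2\,{\bf a}_M \neq 0$.
This covers all aspherical manifolds, all manifolds with nonzero simplicial volume and all lens spaces with fundamental group of order at least three.

\begin{theorem} \label{theo:B}
For every $m \geq 3$, there is a constant $c_m>0$ such that any fully essential $m$-manifolds $M_1,\dots,M_k$ with $k \geq 2$ satisfy
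\[
\sigma(M_1 \sharp \cdots \sharp M_k) \geq c_m \, \frac{k}{(\log k)^2}.
\]
\end{theorem}

The two theorems combine into the main statement of the article.

\begin{corollary} \label{coro:main}
Let $M$ be a fully essential manifold of dimension $m \geq 3$.
Then for every $k \geq 2$,
\[
c_m \, \frac{k}{(\log k)^2} \leq \sigma(\sharp_k M) \leq C_M \, \frac{k}{(\log k)^2}.
\]
\end{corollary}

In view of~\eqref{eq:BS}, the systolic volume of~$\sharp_k M$ then exceeds that of the class~$k\,{\bf a}_M$ by a factor of order at least $(\log k)^{m-2}$.

\medskip

The proof of Theorem~\ref{theo:B} has a by-product of independent interest.
M.~Gromov~\cite[\S6.4]{gro83} showed that an aspherical manifold with total Betti number~$b$ has systolic volume at least $c \, b \, e^{-C\sqrt{\log b}}$.
The exponential factor can be replaced by a power of the logarithm.

\begin{theorem} \label{theo:C}
For every $m \geq 3$, there is a constant $c'_m>0$ with the following property.
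If $M$ is an aspherical $m$-manifold and $b$ is the sum of its Betti numbers over some field, then
\[
\sigma(M) \geq c'_m \, \frac{b}{(\log b)^m}.
\]
\end{theorem}

Products of Buser--Sarnak surfaces show that this order of growth is optimal when $m$ is even.

\medskip

We do not determine the growth rate for essential manifolds which are not fully essential.
For the basic example, namely $\R P^m$ with $m$ odd, our results place it between $k/(\log k)^m$ and $k/(\log k)^2$, see Remark~\ref{rem:RP}.

\medskip

Three sections follow this introduction.
In Section~\ref{sec:upper}, we prove Theorem~\ref{theo:A} by reflecting a thin neighborhood of the codimension one skeleton of~$M$ and passing to a congruence covering.
In Section~\ref{sec:clusters}, we cut an almost extremal cycle into random clusters, so that the set where three clusters meet is small.
In Section~\ref{sec:lower}, we show that each summand claims a definite share of this set, which proves Theorem~\ref{theo:B}, and we derive Theorem~\ref{theo:C}.

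\section{Upper bound on the systolic volume of connected sums} \label{sec:upper}

In this section, we construct a cycle which represents the fundamental class of~$\sharp_k M$, whose systole is bounded from below and whose volume is of order $k/(\log k)^2$.
The idea of gluing thin neighborhoods of the codimension one skeleton comes from~\cite{BB05}, \cite{BB15}.
The use of a reflection group and of its linear representation comes from~\cite{BaS}.
The new ingredient is that our neighborhoods become exponentially thin away from the codimension two skeleton, and that the resulting shortcuts correspond to unipotent matrices.

\subsection{Preliminaries}

\begin{definition} \label{def:cycle}
Let $\Gamma$ be a group and ${\bf a} \in H_m(\Gamma;\Z)$.
A \emph{geometric cycle} representing~${\bf a}$ is a map $f:X \to K(\Gamma,1)$ from a connected closed oriented $m$-pseudomanifold with $f_*[X]={\bf a}$.
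Given a piecewise Riemannian metric on~$X$, let $\sys_f(X)$ be the infimum of the lengths of the loops with nontrivial image in~$\Gamma$.
The \emph{systolic volume}~$\sigma({\bf a})$ is the infimum of $\vol(X)/\sys_f(X)^m$ over all such cycles and metrics.
\end{definition}

The next result, due to I.~Babenko and M.~Brunnbauer, allows us to work with any cycle in the right class.

\begin{theorem}[\cite{bab06}, {\cite[Theorem~10.2]{bru08}}] \label{theo:invariance}
Every connected closed oriented manifold~$M$ of dimension at least three satisfies $\sigma(M)=\sigma({\bf a}_M)$.
\end{theorem}

\subsection{Reflection group of a perforated manifold}

Fix a triangulation of~$M$ and make every simplex regular Euclidean with unit edges.
All constants in this section depend only on this triangulation.
Let $Q$ be the $(m-1)$-skeleton, with its piecewise flat metric~$g_Q$.
Let $D:Q \to [0,1]$ be the distance in~$Q$ to the $(m-2)$-skeleton.
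This function is $1$-Lipschitz and piecewise linear.

Define $Y$ as the mapping cylinder
\[
Y = Q \cup \bigsqcup_\Delta \, \partial\Delta \times [0,1],
\]
where $\Delta$ runs over the $m$-simplices of~$M$ and $(x,0)$ is identified with $x \in Q$.
We regard $Y$ as the manifold obtained from~$M$ by removing an open ball inside each $m$-simplex.
Its boundary components are the spheres $\Sigma_\Delta = \partial\Delta \times \{1\}$.
For $0<\e \leq 1$, endow each cylinder with the metric
\begin{equation} \label{eq:metric}
g_\e = g_Q + \e^2 e^{-2D(x)/\e} \, dt^2.
\end{equation}
The projection $p:Y \to Q$ does not increase lengths.
In an $(m-1)$-simplex~$F$, the level sets of~$D$ are homothetic copies of~$\partial F$ with ratio at most one.
The coarea formula then gives $\int_F e^{-D/\e} \leq \e \vol_{m-2}(\partial F)$, so that
\begin{equation} \label{eq:volY}
\vol(Y,g_\e) = 2\e \int_Q e^{-D/\e} \leq C_0 \, \e^2.
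\end{equation}

\medskip

Let $S$ be the set of pairs $s=(\Delta,F)$, where $F$ is a facet of the $m$-simplex~$\Delta$.
The \emph{mirror} of~$s$ is $Y_s = F \times \{1\} \subseteq \Sigma_\Delta$.
Let $W$ be the right-angled Coxeter group generated by~$S$ in which two generators commute exactly when they involve the same simplex~$\Delta$.
Thus, $W$ is the free product of finite groups $W_\Delta \simeq (\Z/2)^{m+1}$, one for each $m$-simplex.
Following the basic construction of~\cite[Chapter~5]{davis}, set
\[
\U = (W \times Y)/\!\sim
\]
where the relation is generated by $(w,y) \sim (ws,y)$ for $y \in Y_s$.
The image $wY$ of $\{w\} \times Y$ is called a \emph{chamber}.
We give every chamber the metric~$g_\e$.
The group~$W$ acts on~$\U$ properly by isometries, and the folding map $\U \to Y$ preserves the lengths of paths.

Let $S' \subseteq S$.
Over the complement in~$Y$ of the mirrors $Y_s$ with $s \notin S'$, the space~$\U$ is a disjoint union of open sets indexed by the cosets $w\langle S' \rangle$.
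This has the following consequence.
\begin{itemize}
\item[$(*)$] If a path in~$\U$ starts in~$wY$, ends in~$w'Y$, and folds onto a path which meets only mirrors indexed by~$S'$, then $w^{-1}w' \in \langle S' \rangle$.
\end{itemize}

\subsection{Linear representation and displacement}

Let $d=|S|$ and let $(e_s)_{s \in S}$ be the standard basis of~$\Z^d$.
Define a symmetric bilinear form by $B(e_s,e_s)=1$ and, for $s \neq s'$, by $B(e_s,e_{s'})=0$ if $s$ and~$s'$ commute and $B(e_s,e_{s'})=-1$ otherwise.
By a theorem of J.~Tits~\cite[Chap.~V, \S4]{bourbaki}, the formula
\[
\rho(s)v = v-2B(e_s,v)\,e_s
\]
defines a faithful representation $\rho:W \to {\rm GL}_d(\Z)$.
Denote by~$\Vert w \Vert$ the Euclidean operator norm of~$\rho(w)$.

\begin{lemma} \label{lem:unipotent}
There is a constant $K \geq 1$ such that
\begin{enumerate}
\item $\Vert w \Vert \leq K$ if $w$ lies in one of the groups~$W_\Delta$;
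\item $\Vert w \Vert \leq Kn^2$ if $w$ is a word of length at most~$n$ in two noncommuting generators, where $n \geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item concerns finitely many elements.
For the second one, let $s,s'$ be the two generators and put $u=\rho(ss')$.
The plane spanned by $e_s$ and~$e_{s'}$ is invariant under~$u$.
On this plane, $u$ has determinant one and fixes $e_s+e_{s'}$.
On the quotient by this plane, $u$ is the identity.
Hence $(u-1)^3=0$, and the entries of~$u^l$ are polynomials of degree at most two in $l \in \Z$.
Finally, $w$ equals $(ss')^l$ or $(ss')^l s$ with $|l| \leq n$.
\end{proof}

A path of unit length in~$\U$ may cross a number of chambers which is exponential in~$1/\e$.
For this reason, the estimate of~\cite{BC16} in terms of word length, which is used in~\cite{BaS}, is too weak here.
We replace it with a direct estimate on matrix norms.

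\begin{proposition} \label{prop:displacement}
There is a constant $L>0$, independent of~$\e$, such that if a path of length at most one in~$\U$ starts in~$wY$ and ends in~$w'Y$, then
\[
\Vert w^{-1}w' \Vert \leq e^{L/\e}.
\]
\end{proposition}

\begin{proof}
By $(*)$ and Lemma~\ref{lem:unipotent}, we may assume that the path is not constant.
Parametrize it by arclength on~$[0,T]$, and write $D(\tau)$ for the value of~$D$ at the projection to~$Q$ of the point with parameter~$\tau$.
Starting from $\tau_0=0$, define
\[
\ell_j = \max\Big\{ \frac{\e}{10}, \frac{D(\tau_j)}{2} \Big\}
\qquad \text{and} \qquad
\tau_{j+1} = \min\{\tau_j+\ell_j,T\}
\]
until $\tau_n=T$.
Only the last step can be truncated, so $\ell_0+\dots+\ell_{n-1} \leq 2$.
Choose a chamber~$w_jY$ containing the point with parameter~$\tau_j$, with $w_0=w$ and $w_n=w'$.
Let $c_j$ be the path in~$Y$ obtained by folding the portion between $\tau_j$ and~$\tau_{j+1}$.
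We distinguish two cases.

Suppose first that $D(\tau_j) \leq \e/5$.
Then $c_j$ has length at most~$\e/10$ and $D \leq 3\e/10$ along it.
A path joining two different boundary spheres must run through two cylinders from end to end.
In the region $D \leq 3\e/10$, this takes length at least $2\e e^{-3/10}>\e$.
Therefore $c_j$ meets at most one sphere~$\Sigma_\Delta$.
By~$(*)$ and Lemma~\ref{lem:unipotent}, we get $\Vert w_j^{-1}w_{j+1} \Vert \leq K$.

Suppose now that $D(\tau_j) > \e/5$, so that $D(\tau_j)=2\ell_j$.
Then $\ell_j \leq D \leq 3\ell_j$ along~$c_j$.
In particular, $p \circ c_j$ stays in the interior of a single $(m-1)$-simplex $F=\Delta \cap \Delta'$.
The only mirrors that $c_j$ can meet are those of $s=(\Delta,F)$ and $s'=(\Delta',F)$.
By~\eqref{eq:metric}, each passage from one of them to the other has length at least $2\e e^{-3\ell_j/\e}$.
The number of passages is thus at most
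\[
\frac{\ell_j}{2\e} \, e^{3\ell_j/\e} \leq e^{4\ell_j/\e}.
\]
Hence $c_j$ splits into at most $2e^{4\ell_j/\e}$ subpaths, each of which meets at most one mirror.
Applying~$(*)$ to each subpath and using Lemma~\ref{lem:unipotent}, we obtain $\Vert w_j^{-1}w_{j+1} \Vert \leq 4K e^{8\ell_j/\e}$.

Since $10\,\ell_j/\e \geq 1$, both cases give
\[
\log \Vert w_j^{-1}w_{j+1} \Vert \leq \big(10\log(4K)+8\big) \, \frac{\ell_j}{\e}.
\]
Summing over~$j$ proves the proposition with $L=20\log(4K)+16$.
\end{proof}

\subsection{Congruence coverings}

For $q \geq 3$, let $\Theta_q \lhd W$ be the kernel of the reduction of~$\rho$ modulo~$q$.
Its index~$n_q$ is at most~$q^{d^2}$.
Its elements have determinant one, hence even word length.
If $\theta \in \Theta_q$ is nontrivial, some entry of $\rho(\theta)-1$ is a nonzero multiple of~$q$, so
\begin{equation} \label{eq:congruence}
\Vert \theta \Vert \geq q-1.
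\end{equation}
By Minkowski's lemma, $\Theta_q$ is torsion-free.
Having finite index in an infinite free product of finite groups, it is a nontrivial free group.
In particular, it has subgroups of every finite index.

\begin{proof}[Proof of Theorem~\ref{theo:A}]
It suffices to treat large values of~$k$.
Put
\[
q=\lfloor k^{1/d^2} \rfloor
\qquad \text{and} \qquad
\e = \frac{L}{\log(q-2)}.
\]
For $k$ large, we have $q \geq 5$, $\e \leq 1$ and $\e \leq C_1/\log k$.
Choose a subgroup $\Theta \subseteq \Theta_q$ of index $\lceil 2k/n_q \rceil$.
Since $n_q \leq k$, the index of~$\Theta$ in~$W$ lies between $2k$ and~$3k$.
The group~$\Theta$ acts freely on~$\U$, and
\[
N=\Theta \backslash \U
\]
is a connected closed pseudomanifold made of $[W:\Theta]$ copies of~$Y$, glued along their boundaries.
Orient the image of~$wY$ like~$M$ if $w$ has even length and in the opposite way otherwise.
This is an orientation of~$N$, for which half of the chambers are positive.
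By~\eqref{eq:volY},
\begin{equation} \label{eq:volN}
\vol(N) \leq 3\,C_0\,C_1^2 \, \frac{k}{(\log k)^2}.
\end{equation}

\medskip

We first define the map~$f$.
Let $G=\pi_1(M,x_0)$ and let $\Gamma=\pi_1(\sharp_k M)$ be the free product of $k$ copies of~$G$.
By the homotopy extension property, the identity of~$M$ is homotopic to a map~$\kappa$ which sends the closures of all the removed balls to~$x_0$.
Its restriction $\kappa:(Y,\partial Y) \to (M,x_0)$ has degree one.
Select $k$ positive chambers of~$N$.
Send the $i$-th of them by~$\kappa$ to the $i$-th copy of~$M$ in the bouquet $M \vee \dots \vee M$, and send all the other chambers to the base point.
Composing with the classifying map of the bouquet, we obtain a map $f:N \to K(\Gamma,1)$.
The class $f_*[N]$ is the sum of the $k$ copies of~${\bf a}_M$, which is~${\bf a}_{\sharp_k M}$.

\medskip

We now estimate the systole.
Choose $\delta \in (0,1]$ such that every path of length at most~$\delta$ in~$Q$ lies in the open star of a vertex.
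Let $c$ be a loop of length at most~$\delta$ in~$N$.
A lift~$\tilde c$ of~$c$ to~$\U$ joins a point $y \in wY$ to a point $\theta y \in \theta wY$, with $\theta \in \Theta$.
By Proposition~\ref{prop:displacement}, the element $w^{-1}\theta w$ of~$\Theta_q$ has norm at most $e^{L/\e}=q-2$.
It is trivial by~\eqref{eq:congruence}, so $\tilde c$ is closed.

The loop~$\tilde c$ folds into the preimage $Y^v \subseteq Y$ under~$p$ of the open star in~$Q$ of some vertex~$v$.
The set~$Y^v$ is open and contractible, and each $Y^v \cap \Sigma_\Delta$ is empty or path-connected.
Since $\kappa$ is constant on~$\partial Y$, there are elements $h_\Delta \in G$ such that $\kappa$ takes every path in~$Y^v$ from~$\Sigma_\Delta$ to~$\Sigma_{\Delta'}$ to a loop in the class $h_\Delta^{-1}h_{\Delta'}$.
For $w \in W$, let $\iota_w:G \to \Gamma$ be the inclusion of the $i$-th factor if $wY$ projects to the $i$-th selected chamber, and the trivial homomorphism otherwise.

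Consider the graph whose vertices are the elements $w \in W$ and the cosets~$wW_\Delta$, with an edge from $w$ to each~$wW_\Delta$.
It is a tree, because $W$ is the free product of the groups~$W_\Delta$.
Label this edge by~$\iota_w(h_\Delta)$, and the reversed edge by the inverse.
After a small homotopy, $\tilde c$ is piecewise linear.
If it lies in one chamber, it is contractible.
Otherwise, it is a concatenation of finitely many paths, each of which runs in a chamber~$wY$ from some sphere~$\Sigma_\Delta$ to some sphere~$\Sigma_{\Delta'}$.
Assign to such a path the edge path $wW_\Delta,\, w,\, wW_{\Delta'}$.
These edge paths fit together into a closed edge path, and the image of~$c$ in~$\Gamma$ is the product of the labels along it.
In a tree, such a product is trivial.

Thus $\sys_f(N) \geq \delta$.
By Theorem~\ref{theo:invariance}, we have $\sigma(\sharp_k M) \leq \delta^{-m}\vol(N)$, and~\eqref{eq:volN} concludes the proof.
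\end{proof}

\section{Regular cycles and random clusters} \label{sec:clusters}

In this section, we prove the geometric estimate behind both lower bounds.
It says roughly that an almost extremal cycle of volume~$V$ and systole one can be cut into small clusters so that the set where $d+1$ clusters meet has $(m-d)$-dimensional size at most a constant times $V(\log V)^d$.
From now on, $C_m$ denotes a constant which depends only on~$m$ and may change from line to line.

\subsection{Preliminaries}

Our starting point is Gromov's regularization theorem, of which a detailed proof is given in~\cite{bul15}.

\begin{theorem}[{\cite[Theorem~6.4.A]{gro83}}] \label{theo:regular}
There is a constant $\alpha_m>0$ with the following property.
Let $\Gamma$ be a finitely presented group, let ${\bf a} \in H_m(\Gamma;\Z)$ be nonzero and let $0<\eta<\frac12$.
Then ${\bf a}$ is represented by a geometric cycle $(X,f)$ with a piecewise Riemannian metric such that $\sys_f(X)=1$, $\vol(X) \leq \sigma({\bf a})+\eta$, and every ball of radius $R \in [\eta,\frac12]$ has volume at least~$\alpha_m R^m$.
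\end{theorem}

We call such a cycle \emph{regular} if $\eta \leq \frac{1}{20}$.

\medskip

The clusters will be Voronoi cells with random exponential shifts.
This device was introduced in the theory of graph algorithms by G.~Miller, R.~Peng and S.~Xu~\cite{MPX13}.
The next estimate is taken from~\cite{MPVX15}, and we recall its short proof.

\begin{lemma} \label{lem:shifts}
Let $(d_p)_{p \in P}$ be a finite family of real numbers and let $(t_p)_{p \in P}$ be independent exponential random variables of rate~$\beta$.
For $r>0$, let $n$ be the number of indices~$p$ such that
\[
d_p-t_p \leq \min_{p' \in P}\,(d_{p'}-t_{p'})+r.
\]
Then ${\mathbb P}(n \geq l+1) \leq (\beta r)^l$ for every $l \geq 1$.
Consequently, if $\beta r \leq \frac12$, then for every $d \geq 1$,
\[
{\mathbb E}\binom{n}{d+1} \leq 2^{d+1}(\beta r)^d.
\]
\end{lemma}

\begin{proof}
We may assume that $l<|P|$.
Put $\xi_p=t_p-d_p$.
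The density of~$\xi_p$ is at most $\beta$ times its tail function, so for every real number~$z$,
\[
{\mathbb P}(z<\xi_p \leq z+r) \leq \beta r \; {\mathbb P}(\xi_p>z).
\]
Almost surely, the values~$\xi_p$ are distinct.
Condition on the set~$J$ of the indices of the $l$ largest values and on all the values outside~$J$, and let $z$ be the largest of the latter.
The variables $\xi_p$ with $p \in J$ are then independent, each being conditioned on $\xi_p>z$.
If $n \geq l+1$, all of them are at most $z+r$, which has conditional probability at most~$(\beta r)^l$.

For the second assertion, the identity $\binom{n}{d+1}=\sum_{l<n}\binom{l}{d}$ gives
\[
{\mathbb E}\binom{n}{d+1} \leq \sum_{l \geq d}\binom{l}{d}(\beta r)^l = \frac{(\beta r)^d}{(1-\beta r)^{d+1}}. \qedhere
\]
\end{proof}

\subsection{Clusters with small overlaps}

Let $(X,f)$ be a regular cycle of dimension $m \geq 3$ and volume~$V$.
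Let $\bar X \to X$ be the pull-back under~$f$ of the universal covering of~$K(\Gamma,1)$, with the lifted length metric.
If $\bar X$ is disconnected, its components are at infinite distance from each other.
The condition on the systole implies that
\begin{equation} \label{eq:sys1}
{\rm dist}(y,\gamma y) \geq 1 \qquad \text{for all } y \in \bar X \text{ and } \gamma \in \Gamma \setminus \{1\}.
\end{equation}

\begin{proposition} \label{prop:clusters}
There exist a free $\Gamma$-set~$A$ with finitely many orbits, a finite cover of~$X$ by open balls~$B_j$ of radii~$r_j$, finite subsets $A_j \subseteq A$, and a $\Gamma$-equivariant map $y \mapsto \mu_y$ from~$\bar X$ to the probability measures on~$A$ such that
\begin{enumerate}
\item distinct points of~$A_j$ lie in distinct orbits; \label{c1}
\item the functions $y \mapsto \mu_y(a)$ are continuous, and locally only finitely many of them are nonzero; \label{c2}
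\item for every $y \in \bar X$, there is an index~$j$ such that $y$ projects into~$B_j$ and $\supp\mu_y$ lies in a translate of~$A_j$; \label{c3}
\item for $d=2$ and for $d=m$, \label{c4}
\[
\sum_j \binom{|A_j|}{d+1} \, r_j^{m-d} \leq C_m \, V \, \big(\log(2+V)\big)^d.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P \subseteq X$ be a maximal set of points at mutual distances greater than~$\frac{1}{10}$.
The balls of radius~$\frac{1}{20}$ around these points are disjoint, so $|P| \leq C_m V$ by regularity.
Put
\[
\beta = 10\log(2|P|) \leq C_m \log(2+V).
\]
The $m$-dimensional Hausdorff measure of~$X$ is at most~$C_m V$.
By compactness, $X$ is therefore covered by finitely many open balls $B_j=B(x_j,r_j)$ with
\[
r_j \leq \min\Big\{\frac{1}{100},\frac{1}{8\beta}\Big\}
\qquad \text{and} \qquad
\sum_j r_j^m \leq C_m V.
\]

Let $(t_p)_{p \in P}$ be independent exponential variables of rate~$\beta$.
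Let $n_j$ be the number~$n$ of Lemma~\ref{lem:shifts} for $d_p={\rm dist}(x_j,p)$ and $r=4r_j$.
Then
\[
{\mathbb E} \sum_j \binom{n_j}{d+1} \, r_j^{m-d} \leq 2^{d+1}(4\beta)^d \sum_j r_j^m.
\]
By Markov's inequality, with probability at least~$\frac35$, the two sums corresponding to $d=2$ and $d=m$ are both at most five times this bound.
With probability at least $1-|P|e^{-\beta/10}=\frac12$, all the~$t_p$ are at most~$\frac{1}{10}$.
We fix an outcome with both properties.

\medskip

Let $A \subseteq \bar X$ be the preimage of~$P$.
For $a \in A$ above $p \in P$, define
\[
u_a(y) = {\rm dist}(y,a)-t_p,
\qquad \text{and let} \qquad
u(y)=\min_{a \in A} u_a(y).
\]
These functions are $1$-Lipschitz where they are finite.
The function~$u$ is $\Gamma$-invariant, and $u \leq \frac{1}{10}$ by maximality of~$P$.
Choose a lift~$\bar x_j$ of~$x_j$ and set
\[
A_j = \{ a \in A \mid u_a(\bar x_j) \leq u(\bar x_j)+4r_j \}.
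\]
Every point of~$A_j$ is within distance $\frac{1}{10}+\frac{1}{10}+\frac{4}{100}<\frac12$ of~$\bar x_j$.
By~\eqref{eq:sys1}, the set~$A_j$ projects injectively to~$P$, which is~\eqref{c1}.
Its image consists of points counted by~$n_j$.
Thus $|A_j| \leq n_j$, which gives~\eqref{c4}.

Choose $a_j \in A_j$ with $u_{a_j}(\bar x_j)=u(\bar x_j)$, and a partition of unity~$(\psi_j)$ subordinate to the cover~$(B_j)$.
Let $y \in \bar X$ lie above $x \in X$.
If $x \in B_j$, there is a unique $\gamma_j \in \Gamma$ with ${\rm dist}(y,\gamma_j\bar x_j)<r_j$.
Define
\[
\mu_y = \sum_{j \,:\, x \in B_j} \psi_j(x) \, \delta_{\gamma_j a_j}.
\]
This map is equivariant and satisfies~\eqref{c2}.
To check~\eqref{c3}, let $B_j$ be a ball of largest radius among those containing~$x$.
If $x \in B_l$, the points $\gamma_j\bar x_j$ and $\gamma_l\bar x_l$ are at distance less than~$2r_j$.
The function $u_{\gamma_l a_l}-u$ vanishes at the second point, so it is at most~$4r_j$ at the first one.
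This means that $\gamma_l a_l \in \gamma_j A_j$.
\end{proof}

\section{Lower bound on the systolic volume of connected sums} \label{sec:lower}

In this section, we prove Theorem~\ref{theo:B} and Theorem~\ref{theo:C}.
The first one is a special case of the following statement about homology classes.

\begin{theorem} \label{theo:lower}
Let $m \geq 3$ and $k \geq 2$.
Let $\Gamma=G_1 * \dots * G_k$ be a free product of finitely presented groups, with retractions $\pi_i:\Gamma \to G_i$ killing the other factors.
Suppose that ${\bf a} \in H_m(\Gamma;\Z)$ satisfies $(\pi_i)_*{\bf a} \notin R_m(G_i)$ for every~$i$.
Then
\[
\sigma({\bf a}) \geq c_m \, \frac{k}{(\log k)^2}
\]
for some constant $c_m>0$ depending only on~$m$.
\end{theorem}

The argument is a metric relative of H.~Kneser's bound on the number of prime summands of a $3$-manifold~\cite{kne29}.
Three clusters determine a tripod in the Bass--Serre tree of~$\Gamma$, and the center of this tripod is attached to at most one factor.
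On the other hand, every factor needs a definite amount of tripods.

\subsection{Covers with few open sets}

For a compact metric space~$Z$ and an integer $d \geq 1$, the \emph{Hausdorff content} $\HC_d(Z)$ is the infimum of $\sum r_j^d$ over all covers of~$Z$ by balls of radii~$r_j$.
The \emph{Urysohn width} $\UW_{d-1}(Z)$ is the infimum of the numbers~$\omega$ for which $Z$ admits a continuous map to a simplicial complex of dimension $d-1$ with fibers of diameter at most~$\omega$.
The two are related by a theorem of Y.~Liokumovich, B.~Lishak, A.~Nabutovsky and R.~Rotman, see also~\cite{pap20}, \cite{nab22}.

\begin{theorem}[\cite{LLNR}] \label{theo:width}
Every compact metric space~$Z$ satisfies
\[
\UW_{d-1}(Z) \leq C(d) \, \HC_d(Z)^{1/d}
\]
for some constant~$C(d)$ depending only on~$d$.
\end{theorem}

We use it in the following form.

\begin{corollary} \label{coro:width}
For $m \geq 3$, there is a constant $\delta_m>0$ with the following property.
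Let $(X,f)$ be a geometric cycle with $\sys_f(X)=1$, and let $Z \subseteq X$ be a compact subset with $\HC_{m-2}(Z)<\delta_m$.
Then $Z$ is covered by $m-2$ open subsets of~$X$, in each of which every loop has trivial image in~$\Gamma$.
\end{corollary}

\begin{proof}
For $\delta_m$ small enough, $Z$ maps to a finite complex of dimension at most $m-3$ with fibers of diameter at most~$\frac18$.
Subdivide this complex so finely that the preimages of the closed stars of its vertices have diameter less than~$\frac14$.
Color the vertices of its barycentric subdivision by the dimensions of the corresponding simplices, and consider their closed stars in the second barycentric subdivision.
These stars cover the complex, and two stars of the same color are disjoint.
Their preimages form $m-2$ finite families of disjoint compact sets.
Thicken them to open subsets of~$X$ of diameter less than~$\frac12$, keeping the members of each family disjoint, and take the union of each family.
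A loop in such a union lies in an open ball of radius~$\frac12$.
By~\eqref{eq:sys1}, it lifts to a closed loop in~$\bar X$.
\end{proof}

The next lemma is the usual nerve argument, with some room left for elements of order two.

\begin{lemma} \label{lem:nerve}
Let $X$ be a finite polyhedron with a map $\varphi:X \to K(G,1)$.
Suppose that $X$ is covered by open sets $O_1,\dots,O_m$ such that the fundamental group of each component of~$O_l$ has trivial image in~$G$ for $l<m$, and image of order at most two for $l=m$.
Then $\varphi_*H_m(X;\Z) \subseteq R_m(G)$.
\end{lemma}

\begin{proof}
Let $X' \to X$ be the principal $G$-covering defined by~$\varphi$.
Let $E$ be the nerve of the cover of~$X'$ by the components of the preimages of the sets~$O_l$, and color each vertex by the corresponding index~$l$.
The vertices of a simplex have distinct colors, so $\dim E \leq m-1$.
The action of~$G$ on~$E$ preserves the colors, and a vertex of color $l<m$ has trivial stabilizer.
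Hence the action is free outside an invariant set~$E_0$ of vertices whose stabilizers have order two.

A partition of unity on~$X$ gives an equivariant map $X' \to E$.
Therefore, $\varphi_*$ factors through the Borel equivariant homology group~$H_m^G(E;\Z)$.
For dimensional reasons,
\[
H_m^G(E,E_0;\Z) = H_m(E/G,E_0/G;\Z)=0.
\]
So $H_m^G(E;\Z)$ is generated by the image of $H_m^G(E_0;\Z)$.
The latter is a direct sum of groups $H_m(H;\Z)$ with $H \subseteq G$ of order two.
\end{proof}

\subsection{Branching in the Bass--Serre tree}

Under the assumptions of Theorem~\ref{theo:lower}, let $(X,f)$ be a regular cycle of volume~$V$ representing~${\bf a}$.
We keep the notation of Proposition~\ref{prop:clusters}.

Let $\T$ be the tree whose vertices are the elements $\gamma \in \Gamma$ and the cosets~$\gamma G_i$, with an edge of unit length between $\gamma$ and each~$\gamma G_i$.
A vertex~$\gamma G_i$ is said to be \emph{of type~$i$}.
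Since $\Gamma$ acts freely on~$A$, there is an equivariant map $\lambda:A \to \Gamma$.
For a nonempty finite set $A' \subseteq A$, denote by $\T(A')$ the subtree spanned by~$\lambda(A')$.

\begin{definition}
The set~$A'$ \emph{branches in type~$i$} if some vertex of type~$i$ has valence at least three in~$\T(A')$.
Let $Z_i \subseteq X$ be the union of the closures of the balls~$B_j$ for which $A_j$ branches in type~$i$.
\end{definition}

A vertex of valence at least three in~$\T(A_j)$ is the center of a tripod spanned by three points of~$\lambda(A_j)$.
Thus, $A_j$ branches in at most $\binom{|A_j|}{3}$ types.
Item~\eqref{c4} of Proposition~\ref{prop:clusters} with $d=2$ yields
\begin{equation} \label{eq:total}
\sum_{i=1}^k \HC_{m-2}(Z_i) \leq C_m \, V \, \big(\log(2+V)\big)^2.
\end{equation}

Away from~$Z_i$, the factor~$G_i$ sees the cycle as if it were a graph.

\begin{lemma} \label{lem:two}
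For every~$i$, the complement $X \setminus Z_i$ is covered by two open subsets $O$ and~$O'$ of~$X$ such that
\begin{enumerate}
\item every loop in~$O$ has trivial image in~$G_i$;
\item the fundamental group of every component of~$O'$ has image of order at most two in~$G_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y \in \bar X$, put $\T_y=\T(\supp\mu_y)$.
Let $b(y) \in \T_y$ be the barycenter of~$\lambda_*\mu_y$, that is, the unique point of~$\T$ which minimizes
\[
z \mapsto \sum_{a \in A} \mu_y(a) \, {\rm dist}(z,\lambda(a))^2.
\]
The map $b:\bar X \to \T$ is equivariant, and it is continuous by item~\eqref{c2} of Proposition~\ref{prop:clusters}.
Let $\bar O$ be the set of points~$y$ such that $b(y)$ is not a vertex of type~$i$.
Let $\bar O'$ be the set of points~$y$ lying above $X \setminus Z_i$ such that $b(y)$ is at distance less than one from a vertex of type~$i$.
Both sets are open and invariant.
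Their projections $O$ and~$O'$ cover $X \setminus Z_i$.

\medskip

Remove from~$\T$ all the vertices of type~$i$.
Each remaining component contains elements of~$\Gamma$, and $\pi_i$ takes a single value on them, since it kills the other factors.
If $\gamma$ preserves a component, it follows that $\pi_i(\gamma)=1$.
Now, a loop in~$O$ lifts to a path in~$\bar O$ from some point~$y$ to~$\gamma y$.
The image of this path under~$b$ lies in one component, which is then preserved by~$\gamma$.
This proves the first item.

\medskip

Let $y \in \bar O'$ and let $v$ be the unique vertex of type~$i$ at distance less than one from~$b(y)$.
The subtree~$\T_y$ contains~$b(y)$ and is spanned by elements of~$\Gamma$.
Hence it contains~$v$, and $v$ has valence at least two in it.
By item~\eqref{c3} of Proposition~\ref{prop:clusters} and the definition of~$Z_i$, the support of~$\mu_y$ does not branch in type~$i$.
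So $v$ has exactly two neighbors in~$\T_y$.
They form a two-element subset $\Pi(y)$ of~$\Gamma$.

If $y' \in \bar O'$ is close to~$y$, it determines the same vertex~$v$, and $\supp\mu_{y'}$ contains $\supp\mu_y$.
Thus $\Pi(y')=\Pi(y)$.
The map~$\Pi$ is therefore locally constant and equivariant, so the stabilizer in~$\Gamma$ of a component of~$\bar O'$ preserves a two-element subset of~$\Gamma$.
As $\Gamma$ acts freely on itself, this stabilizer has order at most two, and so has its image in~$G_i$.
This proves the second item.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{theo:lower}]
Suppose that $\HC_{m-2}(Z_i)<\delta_m$ for some~$i$.
The $m-2$ open sets of Corollary~\ref{coro:width} and the two open sets of Lemma~\ref{lem:two} cover~$X$.
Lemma~\ref{lem:nerve}, applied to the composite map $X \to K(\Gamma,1) \to K(G_i,1)$, then shows that $(\pi_i)_*{\bf a} \in R_m(G_i)$, contrary to our assumption.
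Hence every term in the left-hand side of~\eqref{eq:total} is at least~$\delta_m$, and
\[
k \, \delta_m \leq C_m \, V \, \big(\log(2+V)\big)^2.
\]
Either $V \geq k$, or $\log(2+V) \leq 2\log k$.
In both cases, $V \geq c_m \, k/(\log k)^2$.
Since $V$ can be taken arbitrarily close to~$\sigma({\bf a})$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:B}]
Let $M=M_1 \sharp \cdots \sharp M_k$.
Since $m \geq 3$, its fundamental group is the free product of the fundamental groups of the summands, and the $i$-th retraction takes ${\bf a}_M$ to~${\bf a}_{M_i}$.
We conclude by Theorem~\ref{theo:lower} and the inequality $\sigma(M) \geq \sigma({\bf a}_M)$.
\end{proof}

\subsection{Systolic volume and Betti numbers}

The case $d=m$ of Proposition~\ref{prop:clusters} controls the rank of the cap product with a homology class.

\begin{proposition} \label{prop:cap}
Let $\Gamma$ be a finitely presented group, let ${\bf a} \in H_m(\Gamma;\Z)$ with $m \geq 3$, and let $\F$ be a field.
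For every~$l$, the rank of the cap product with~${\bf a}$, as a map $H^l(\Gamma;\F) \to H_{m-l}(\Gamma;\F)$, is at most
\[
C_m \, \sigma({\bf a}) \, \big(\log(2+\sigma({\bf a}))\big)^m.
\]
\end{proposition}

\begin{proof}
We may assume that ${\bf a} \neq 0$.
Apply Proposition~\ref{prop:clusters} to a regular cycle $(X,f)$ of volume~$V$ representing~${\bf a}$.
Let $E$ be the simplicial complex whose simplices are the nonempty subsets of the translates of the sets~$A_j$.
By~\eqref{c1}, the group~$\Gamma$ acts freely on~$E$, and an ordering of the orbits of~$A$ turns $E/\Gamma$ into a $\Delta$-complex.
By~\eqref{c4}, the number~$h$ of its $m$-simplices is at most $C_m V (\log(2+V))^m$.

By \eqref{c2} and~\eqref{c3}, the measures~$\mu_y$ define a continuous equivariant map $\bar X \to E$.
Hence $f$ factors up to homotopy through~$E/\Gamma$, and ${\bf a}$ is the image of a simplicial $m$-cycle~$z$ of~$E/\Gamma$.
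The cap product of an $l$-cochain with~$z$ is a linear combination of the back $(m-l)$-faces of the $m$-simplices, and there are at most $h$ such faces.
The rank in question is thus at most~$h$.
Finally, let $V$ tend to~$\sigma({\bf a})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:C}]
If $M$ is aspherical, the cap product with~${\bf a}_M$ is the Poincar\'e duality isomorphism.
Summing the bound of Proposition~\ref{prop:cap} over~$l$ gives
\[
b \leq C_m \, \sigma(M) \, \big(\log(2+\sigma(M))\big)^m.
\]
Since $b \geq 2$, either $\sigma(M) \geq b$ or $\log(2+\sigma(M)) \leq 2\log b$, and the result follows.
\end{proof}

\begin{remark} \label{rem:RP}
Let $m \geq 3$ be odd and $M=\sharp_k \R P^m$.
With $\Z/2$ coefficients, the cap product with~${\bf a}_M$ has rank~$k$ in degree one.
Proposition~\ref{prop:cap} and Theorem~\ref{theo:A} thus give
\[
c \, \frac{k}{(\log k)^m} \leq \sigma(\sharp_k \R P^m) \leq C \, \frac{k}{(\log k)^2}
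\]
with constants depending only on~$m$.
The proof of Theorem~\ref{theo:lower} does not apply here, because all vertices of type~$i$ have valence two and the sets~$Z_i$ are empty.
We do not know whether the upper bound is sharp in this case.
\end{remark}

\end{document}
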